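\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\D}{\mathcal D}
\newcommand{\LL}{\mathcal L}
\newcommand{\PP}{\mathcal P}
\newcommand{\kk}{\mathbf k}
\newcommand{\dv}{\operatorname{div}_\tau}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\osc}{osc}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\title[Regularity of One-Dimensional Brakke Flows]{Almost Everywhere Regularity for One-Dimensional Integral Brakke Flows in $\mathbb R^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that almost every time slice of a one-dimensional integral Brakke flow in $\R^n$ is smooth outside a closed set of zero length, with no assumption on the multiplicity. We also show that the space-time form of this statement, which Brakke proved for flows of unit density, is false for integral flows in every dimension.
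\end{abstract}

\maketitle

\section{Introduction}

A one-dimensional \emph{integral Brakke flow} in an open set $U\subset\R^n$ is a family of rectifiable sets with positive integer multiplicities which moves by curvature in a weak sense: length is lost at least as fast as under curve shortening flow. Junctions, changes of topology and sudden loss of mass are all permitted. By a theorem of Allard and Almgren \cite{AA}, the flows which do not move are the integral stationary geodesic networks.

Brakke \cite{Br} proved in every dimension that, at almost every time, almost every point has a space-time neighborhood in which the flow is smooth, provided that the multiplicity is one almost everywhere (see also \cite{KaT,To}). It has been a long-standing question whether this \emph{unit density hypothesis} can be dropped. The difficulty is to understand a flow near a plane of multiplicity $k\ge2$.

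There has been recent progress for static flows. Bosch \cite{Bo} bounded the number of singular points of a geodesic network near a multiplicity $k$ line, and the preprint \cite{OA} establishes almost everywhere regularity of stationary integral varifolds of any dimension. For moving flows, the closest result we know is due to Kim and Tonegawa \cite{KiT}. They construct particular planar flows whose slices are, at almost every time, locally finite unions of $W^{2,2}$ curves.

In this paper, we settle the question for arbitrary flows of curves in any codimension. The answer is positive for time slices and negative in space-time.

\subsection{Main Theorems}

\begin{theorem}\label{main}
Let $(\mu_t)$ be a one-dimensional integral Brakke flow in an open set $U\subset\R^n$, $n\ge2$. For almost every $t$ there is a relatively closed set $\Sigma_t\subset\spt\mu_t$ with $\mathcal H^1(\Sigma_t)=0$ such that, near each point of $\spt\mu_t\setminus\Sigma_t$, the measure $\mu_t$ is a constant integer multiple of length on a smooth embedded curve.
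\end{theorem}

\begin{theorem}\label{example}
Let $1\le d<n$, and let $E\subset(0,1)$ be compact and nowhere dense, possibly of positive measure. There is a $d$-dimensional integral Brakke flow $(\mu_t)_{0<t<1}$ in an open subset of $\R^n$ with the following property. For every $t\in E$ we have $\mu_t\ne0$, and no point of $\spt\mu_t$ has a space-time neighborhood in which the support of the flow is a smooth family of embedded submanifolds.
\end{theorem}

Theorem \ref{main} cannot be deduced from curvature bounds on a single slice. The union of a line with the graph of a smooth function vanishing on a fat Cantor set has bounded curvature, and its singular set has positive length. We do not know whether $\Sigma_t$ is locally finite for almost every $t$, or whether Theorem \ref{main} holds for $d\ge2$.

The proof of Theorem \ref{main} is a unique continuation argument, and it borrows several ideas. The structure theorem below adapts the one in \cite{Bo}. Gluing local approximations into a center is Almgren's idea \cite{Al}, and approximation to infinite order at almost every point was obtained for stationary varifolds in \cite{BDF}. Our energy estimate is related to the relative entropy method of \cite{FHLS}. The weight in our Carleman estimate comes from the theory of linear parabolic equations \cite{Po,EF}. Theorem \ref{example} is much easier. It rests on a nonlinear version of Tychonoff's example \cite{Ty}, of a kind familiar in control theory \cite{LR}.

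\subsection{Paper Organization} Section \ref{s:flows} defines Brakke flows, and Section \ref{s:structure} describes a single time slice near a line. Section \ref{s:technical} states the main technical theorem and sketches its proof. The local estimates are in Sections \ref{s:models} to \ref{s:centering}, and Section \ref{s:carleman} sums them into a Carleman estimate. The main technical theorem is proved in Section \ref{s:global}, and Theorems \ref{main} and \ref{example} in Section \ref{s:proof}.

\section{Brakke Flows}\label{s:flows}

In this section $U\subset\R^n$ is open and $J$ is an open interval.

\begin{definition}
An \emph{integral varifold} in $U$ is a Radon measure $V=\Theta\,\mathcal H^1|_S$, where $S$ is countably $1$-rectifiable and $\Theta$ takes positive integer values. We write $\tau$ for its unit tangent, $\partial_\tau$ for the derivative along $\tau$, and $\dv Y=\tau\cdot\partial_\tau Y$. It has \emph{curvature} $H\in L^1_{loc}(V)$ if
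\begin{equation}\label{fv}
\int\dv Y\,dV=-\int Y\cdot H\,dV\qquad\text{for all }Y\in C^1_c(U;\R^n).
\end{equation}
\end{definition}

\begin{definition}
An \emph{integral Brakke flow} is a locally bounded family $(\mu_t)_{t\in J}$ of Radon measures on $U$ with the following properties. For almost every $t$, $\mu_t$ is an integral varifold with curvature $H$. The function $|H|^2$ is locally integrable for $d\mu:=d\mu_t\,dt$. Finally, for all $t_1<t_2$ and $0\le f\in C^1_c(U\times[t_1,t_2])$,
\[\int f\,d\mu_{t_2}-\int f\,d\mu_{t_1}\le\int_{t_1}^{t_2}\!\!\int\big(f_t+\nabla f\cdot H-f|H|^2\big)\,d\mu_t\,dt .\]
The definition in dimension $d$ is the same, with $d$-dimensional varifolds.
\end{definition}

Let $\M=\spt\mu\subset U\times J$ and $\Box f=f_t-\dv\nabla f$. By the Riesz theorem there is a Radon measure $\omega\ge|H|^2\mu$ such that
\begin{equation}\label{omega}
\int f\,d\omega=\int(f_t+\nabla f\cdot H)\,d\mu=\int\Box f\,d\mu\qquad\text{for all }f\in C_c^2(U\times J).
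\end{equation}
We use the following standard facts. The first is in \cite[Chapter 5]{Br}. The others follow from Huisken's monotonicity formula and the fact that the Gaussian density is at least one on $\M$; see \cite[Chapter 3]{To} and \cite[Chapter 4]{Ec}.

\begin{proposition}\label{standard}
Every integral Brakke flow has the following properties.
\begin{enumerate}
\item $H\perp\tau$ almost everywhere.
\item Locally there is $\Lambda$ with $\mu_t(B_r(X))\le\Lambda r$ for all small $r$.
\item Let $(X_0,t_0)\in\M$ and $\varrho=(4\pi(t_0-t))^{-1/2}e^{-|X-X_0|^2/4(t_0-t)}$. If $t_1<t_0$ and $0\le f\in C^2_c(U\times[t_1,t_0])$, then
\[f(X_0,t_0)\le\int f\varrho\,d\mu_{t_1}+\int_{t_1<t<t_0}(\Box f)\varrho\,d\mu.\]
\item There is $c>0$ such that if $(X,t)\in\M$, $cr^2\le t-t'\le2cr^2$ and $B_r(X)\times[t',t]\subset U\times J$, then $\mu_{t'}(B_r(X))\ge cr$.
\end{enumerate}
\end{proposition}

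At almost every time, the flow is nearly static at small scales.

\begin{lemma}[Typical Times]\label{typical}
Almost every $t_0$ has the following properties as $r\to0$, for every compact $K\subset U$.
\begin{enumerate}
\item $\omega(K\times[t_0-r^2,t_0+r^2])=O(r^2)$.
\item If $f\in C^2_c(\R^n)$, then $\int f(\frac{\cdot-X}{r})\,d(\mu_t-\mu_{t_0})=o(r)$, uniformly for $X\in K$ and almost all $|t-t_0|\le r^2$.
\item Given $\delta>0$, if $r$ is small then $\mu_{t_0}(B_{\delta r}(X))\ge c\delta r$ for all $(X,t)\in\M$ with $X\in K$ and $|t-t_0|\le r^2$.
\end{enumerate}
We call such times \emph{typical}. At a typical time, $\spt\mu_{t_0}$ is the time $t_0$ slice of $\M$.
\end{lemma}

\begin{proof}
A monotone function is differentiable almost everywhere, which gives (1). Integrate \eqref{omega} between $t$ and $t_0$, as we may for $t,t_0$ outside a fixed null set. By (1) and Cauchy--Schwarz, the integral in (2) is $O(r^2)+r^{-1}O(r^{3/2})O(r)$. Property (3) follows from (2) and Proposition \ref{standard}(4).
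\end{proof}

\section{A Structure Theorem}\label{s:structure}

From now on we write $X=(x,y)\in\R\times\R^{n-1}$ and $\tau=(\tau_1,\tau^y)$. The notation $P\lesssim P'$ means $P\le CP'$, where $C$ depends only on $n$, on $\Lambda$, and on any fixed radii and test functions in the statement.

\begin{theorem}[Structure Theorem]\label{structure}
Fix $0<\rho<\rho'$. Let $V$ be an integral varifold in $\{|x|<\rho'\}$ with mass at most $\Lambda$, support in $\{|y|\le\epsilon\}$, and $\int|H|\,dV\le\epsilon$. If $\epsilon$ is small enough, then over $\{|x|<\rho\}$, $V$ is a finite sum of graphs of functions with Lipschitz constant $\lesssim\epsilon$.
\end{theorem}

\begin{proof}
Below, $F(x)$ denotes cutoff functions, and we shrink the interval slightly at each step. Taking $Y=F^2(0,y)$ in \eqref{fv} gives $\int F^2|\tau^y|^2dV\lesssim\epsilon^2$.

Let $e$ be a unit vector perpendicular to the $x$-axis, and take $Y=Ff(X\cdot e)e$ with $|f|\le1$. By the area formula,
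\[\Big|\int f'(c)\sum_{X\cdot e=c}\Theta F|\tau\cdot e|\,dc\Big|=\Big|\int Ff'\,(\tau\cdot e)^2dV\Big|\lesssim\epsilon .\]
Since $f'$ can be any test function of $L^1$ norm one, the sum is $\lesssim\epsilon$ for almost every $c$. As $\Theta\ge1$, it follows that $|\tau^y|\le C_1\epsilon$ almost everywhere. Orient $\tau$ so that $\tau_1>0$.

Let $S_x=\sum\Theta\,\delta_y$ be the slice of $V$ over $x$. Using horizontal fields in \eqref{fv}, we find that for $x<x'$ outside a null set, and all $f\in C^1$,
\[\int\tau_1f\,dS_{x'}-\int\tau_1f\,dS_x=\int_{(x,x')\times\R^{n-1}}(\tau_1\partial_\tau f+fH_1)\,dV .\]
With $f=1$, this shows that the masses of the slices are bounded and differ by $O(\epsilon)$. They are integers, so they are equal.

Next let $B\subset\spt S_x$. Let $f$ be a smoothing of the indicator function of the expanding region $\{(x'',y):\operatorname{dist}(y,B)\le2C_1\epsilon(x''-x)\}$, chosen so that $\partial_\tau f\ge0$. In the limit we get
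\[S_{x'}\big(\{\operatorname{dist}(\cdot,B)\le2C_1\epsilon(x'-x)\}\big)\ge S_x(B)-C\epsilon ,\]
and the term $C\epsilon$ can be dropped by integrality. By Hall's marriage theorem, the atoms of $S_x$ and $S_{x'}$ can be matched with displacement at most $2C_1\epsilon(x'-x)$. So $x\mapsto S_x$ is a Lipschitz multiple-valued function of one variable. Such a function is a sum of Lipschitz functions \cite[Proposition 1.2]{DS}.
\end{proof}

\section{Main Technical Theorem}\label{s:technical}

Let $Q_r(x_0,t_0)=\{|x-x_0|<r,\ |t-t_0|<r^2\}$ and $Q_r=Q_r(0,0)$. In Sections \ref{s:technical} to \ref{s:global}, $(\mu_t)_{|t|<64}$ is an integral Brakke flow in $\{|x|<8\}$, the set $\M$ is bounded, and $\mu_t(B_r)\le\Lambda r$ for every ball. We fix an integer $k\ge1$. We identify a set of pairs $(x,t)$ with the part of space-time above it.

\begin{definition}
A \emph{model} on a cylinder $Q$ is a smooth solution $v:Q\to\R^{n-1}$ of curve shortening flow,
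\[v_t=\frac{v_{xx}}{1+|v_x|^2},\]
with $|v_x|\le1$. Its \emph{height} is the supremum of $|y-v(x,t)|$ on $\M$ over $Q$. Let $m(Q)$ be the infimum of the heights of all models on $Q$. Let $\osc(x,t)$ be the diameter of the fiber of $\M$ over $(x,t)$. Thus $\osc\le2m(Q)$ on $Q$.
\end{definition}

\begin{definition}
We say that $\mu_t$ is a \emph{$k$-cover} over an interval if the projection of $|\tau_1|\mu_t$ to that interval is $k\,dx$. A cylinder is \emph{full} if $\mu_t$ is a $k$-cover over its base for at least $99\%$ of its times.
\end{definition}

\begin{definition}
Let $v$ be a model on a cylinder $Q$ of radius $8r$. The pair $(Q,v)$ is \emph{flat}, with parameters $\kappa$ and $m$, if $Q$ is full, $|v_x|\le\frac12$, $r|v_{xx}|\le\kappa$, the height of $v$ is at most $m$, and
\[\eta:=\kappa+(m/r)^{1/2}\]
is small. Every statement about flat pairs is asserted for $\eta$ below a threshold depending only on $n$ and $\Lambda$.
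\end{definition}

We usually state estimates for $r=1$, and apply them after parabolic rescaling.

\begin{theorem}\label{technical}
There is $\epsilon_0=\epsilon_0(n,\Lambda)>0$ with the following property. Suppose that $(Q_8,0)$ is flat, and let
\[Z=\Big\{(x,t)\in Q_1:\ \osc(x,t)=0,\ \int_{|x|<6}|H|^2d\mu_t\le\epsilon_0^2\Big\}.\]
Then for almost every $(x,t)\in Z$, the measure $\mu_t$ is $k$ times a smooth graph over a neighborhood of $x$.
\end{theorem}

\begin{proof}[Proof sketch]
The sheets of the flow may collide and branch, so they satisfy no equation individually. However, the squared distance to a model satisfies one linear differential inequality, up to an error $\eta m^2$. The errors are small enough that these inequalities can be summed into a Carleman estimate around a suitable center.

At a density point $(z,t_0)$ of $Z$, the quantity $m(Q_r)$ vanishes to infinite order. Suppose that the sheets are close together within distance $R$ of $z$, for $|t-t_0|<r^2$. The Carleman estimate shows that they are much closer within distance $cR$ of $z$, for a shorter time. By using many points $z$ at once, we can repeat this indefinitely on a fixed interval. On that interval the sheets coincide at time $t_0$.
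\end{proof}

\section{Models}\label{s:models}

\begin{lemma}\label{models}
Fix $0<\rho<\rho'$.
\begin{enumerate}
\item Let $v,w$ be models on $Q_{\rho'}$. On $Q_\rho$, each derivative of $v-w$ is $\lesssim\sup|v-w|$, and each derivative of $v$ other than $v$ and $v_x$ is $\lesssim\sup|v_{xx}|$.
\item The infimum defining $m(Q)$ is attained. We call a minimizer \emph{optimal}.
\item Let $w$ be sufficiently close in $C^4(Q_{\rho'})$ to an affine function of $x$ with slope at most $\frac34$, and let $e=w_t-w_{xx}/(1+|w_x|^2)$. Then there is a model $v$ on $Q_\rho$ with $|v-w|\lesssim\|e\|_{C^1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\alpha(p)=(1+|p|^2)^{-1}$. Each component of $v_x$ solves $u_t=(\alpha(v_x)u_x)_x$. So the De Giorgi--Nash and Schauder estimates \cite{LSU} bound all derivatives of $v_x$ in the interior. This gives (2) by compactness. It also gives (1), because $v-w$ solves a linear parabolic system with smooth coefficients, and affine functions of $x$ are models.

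For (3), let $\alpha_0$ be the value of $\alpha$ for the affine function, and let $\chi$ be a cutoff equal to $1$ on $Q_\rho$. Solve
\[\zeta_t-\alpha_0\zeta_{xx}=\chi\big[-e+(\alpha(w_x+\zeta_x)-\alpha(w_x))w_{xx}+(\alpha(w_x+\zeta_x)-\alpha_0)\zeta_{xx}\big]\]
with zero initial data, by the contraction principle in a parabolic H\"older space. Then take $v=w+\zeta$.
\end{proof}

Given a model $v$, let $\Gamma_t$ be its graph. Let $\xi(x,t)$ be the unit tangent of $\Gamma_t$ with $\xi_1>0$, let $\kk(x,t)$ be its curvature vector, and let $h=y-v$. Observe that $|\partial_\tau h|=|\tau^y-\tau_1v_x|$ is comparable to the distance from $\tau$ to $\pm\xi$. Since $v_t=\xi_1^2v_{xx}$,
\begin{equation}\label{boxh}
\Box h=(\tau_1^2-\xi_1^2)v_{xx},\qquad\Box|h|^2=2h\cdot\Box h-2|\partial_\tau h|^2 .
\end{equation}
Hence, for a cutoff $\chi(x,t)$ on whose support $v_{xx}$ is bounded,
\begin{equation}\label{cutoff}
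\Box(\chi^2|h|^2)\le-\chi^2|\partial_\tau h|^2+C\big(\chi^2+|\chi_t|+|\chi_{xx}|+\chi_x^2\big)|h|^2 .
\end{equation}

\begin{lemma}[Height Bound]\label{height}
Let $v$ be a model on $Q_2$ of height at most $m$. For $0<\delta\le\frac14$, let $S_\delta=(-1,1)\times(-3\delta^2,-2\delta^2)$. Then on $\M$,
\[\sup_{Q_1}|h|^2\lesssim\int_{Q_2}|h|^2d\mu,\qquad\sup_{Q_\delta}|h|^2\lesssim\delta^{-3}\int_{S_\delta}|h|^2d\mu+e^{-c/\delta^2}m^2,\]
with constants independent of $\delta$.
\end{lemma}

\begin{proof}
Apply Proposition \ref{standard}(3) to $f=e^{-Ct}\chi^2|h|^2$. By \eqref{cutoff}, $\Box f\lesssim|h|^2$, and $\Box f\le0$ where $\chi$ is locally constant. For the first bound, take $\chi\in C_c^\infty(Q_{3/2})$ equal to $1$ on $Q_{5/4}$. For the second, take $\chi=\chi(x)$ supported in $(-1,1)$ and equal to $1$ on $[-\frac12,\frac12]$, and average over $t_1\in(-3\delta^2,-2\delta^2)$.
\end{proof}

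\begin{lemma}\label{holes}
If $Q_8$ is full, then $\M$ has a point over every point of $Q_7$.
\end{lemma}

\begin{proof}
Suppose there is none over $(x_0,t_0)$. For small $\delta$, the function $F=(\delta^2-(x-x_0)^2)_+^4$ satisfies $\int F\,d\mu_t=0$ for almost all $t$ near $t_0$. Since $\Box F=-\tau_1^2F''\le C_\delta F$, \eqref{omega} and Gronwall's inequality give $\int F\,d\mu_t=0$ at almost all later times. But $\mu_t$ is a $k$-cover for most $t\in(49,64)$.
\end{proof}

\section{Expansions}\label{s:expansions}

In this section $(Q_8,v)$ is flat, with parameters $\kappa$ and $m$. Put $g=H-\kk$, and let $\|g\|_\rho$ be its $L^2(\mu_t)$ norm over $\{|x|<\rho\}$. The \emph{relative dissipation} is the measure
\[\D=\omega-|H|^2\mu+|g|^2\mu\ \ge\ |g|^2\mu .\]
By \eqref{fv} and \eqref{omega}, for $f$ supported over a compact subset of $Q_8$,
\begin{equation}\label{D}
\int f\,d\D=\int L_f\,d\mu,\qquad L_f:=\Box f+f|\kk|^2+2\dv(f\kk).
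\end{equation}

\begin{lemma}[Tilt Control]\label{tilt}
For $\rho<\rho'<8$ and almost every $t$,
\[\D(Q_\rho)\lesssim1,\qquad\int_{Q_\rho}|\partial_\tau h|^2d\mu\lesssim m^2,\qquad\int_{|x|<\rho}|\partial_\tau h|^2d\mu_t\lesssim m(1+\|g\|_{\rho'}).\]
\end{lemma}

\begin{proof}
For the first bound, put $f=\chi^2$ in \eqref{omega} and absorb the term $\nabla f\cdot H$. The second follows from \eqref{omega} and \eqref{cutoff}. For the third, put $Y=\chi^2(-v_x\cdot h,h)$ in \eqref{fv}, and note that $\dv Y=\chi^2|\partial_\tau h|^2+O(m)$.
\end{proof}

An \emph{integrand} is a function $L(x,y,t,\tau)$ which is even in $\tau$.

\begin{lemma}\label{first}
We have $\D(Q_7)\lesssim m^{1/2}$. Moreover, let $\rho<\rho'<8$, and let $L$ be a bounded integrand which is supported in $\{|x|\le\rho\}$ and Lipschitz in $(y,\tau)$. Then for almost every $|t|<49$,
\[\Big|\int L\,d\mu_t-k\int_{\Gamma_t}L\Big|\lesssim m^{1/2}(1+\|g\|_{\rho'}^2).\]
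\end{lemma}

\begin{proof}
Call the right side $\mathcal E(t)$. By Lemma \ref{tilt}, the integral of $(|h|+|\partial_\tau h|)(1+|H|)$ over $\{|x|\le\rho\}$ is $\lesssim\mathcal E$. Fix a smooth $F(x,t)\ge0$ supported in $\{|x|\le\rho\}$ with $\int_{\Gamma_t}F=1$ for all $t$, and put $M(t)=\int F\,d\mu_t$. We claim that for almost every $|t|<60$,
\begin{equation}\label{const}
\int L\,d\mu_t=M(t)\int_{\Gamma_t}L+O(\mathcal E).
\end{equation}
We may replace $L$ by $L_0(x)=L(x,v,t,\xi)$. There is a compactly supported $\Xi(x)$ with $\xi_1\Xi_x=L_0-F\int_{\Gamma_t}L$. Now $\dv(\Xi\xi)=\xi_1\Xi_x+O(|\partial_\tau h|)$. Also $\xi\cdot H=O(|\partial_\tau h||H|)$, because $H\perp\tau$. So \eqref{fv} with $Y=\Xi\xi$ gives \eqref{const}.

Since $\Gamma_t$ moves by curvature, $\int_{\Gamma_t}L_F=\frac d{dt}\int_{\Gamma_t}F=0$. By \eqref{D} and \eqref{const}, for almost all $-60<t_1<t_2<60$,
\[M(t_2)-M(t_1)+\int_{t_1<t<t_2}F\,d\D=O(m^{1/2}).\]
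When $\mu_t$ is a $k$-cover, \eqref{const} with $L=F|\tau_1|/\xi_1$ gives $M(t)=k+O(\mathcal E)$. There are such times with $\|g\|_{\rho'}\lesssim1$ in both $(-60,-50)$ and $(50,60)$. Hence $\int_{|t|<50}F\,d\D\lesssim m^{1/2}$, and $M=k+O(m^{1/2})$ for almost every $|t|<50$. This proves the second assertion. For the first, take $\rho>7$ and $F>0$ on $\{|x|\le7\}$.
\end{proof}

Let $\rho<\rho'\le7$, and suppose that $|t|<49$ and $\|g\|_{\rho'}\le\epsilon_0$. Apply Theorem \ref{structure} along the tangent line of $v$ at the origin. It shows that over $\{|x|<\rho\}$, $\mu_t$ is a sum of graphs of Lipschitz functions $v+h_i$, where $p_i:=\partial_xh_i$ satisfies
\begin{equation}\label{slope}
|p_i|\lesssim\kappa+m+\|g\|_{\rho'} .
\end{equation}
By Lemma \ref{first}, for almost every such $t$ there are exactly $k$ graphs. We call these times \emph{good}, and the others \emph{bad}. We will use only finitely many pairs $(\rho,\rho')$. We fix $\epsilon_0$ so that it works for all of them, and so that $|p_i|\le\frac18$. For a function $P(x,t,h,p)$, write
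\[\langle P\rangle=\int_{\text{good }t}\sum_{i=1}^k\int P(x,t,h_i,p_i)\,dx\,dt .\]

\begin{definition}
For a smooth integrand $L$, let $\LL(x,t,h,p)$ be the value of $L\,ds/dx$ on a graph of height $v+h$ and slope $v_x+p$. Let $\LL_j$ be the term of degree $j$ in its Taylor expansion in $(h,p)$. We say that $L$ is \emph{null} if, for every smooth $\zeta(x,t)$, the space-time integral of $L$ over the graph of $v+\epsilon\zeta$ is $O(\epsilon^2)$.
\end{definition}

\begin{lemma}\label{second}
If $L$ is null and compactly supported over $Q_\rho$, then
\[\int L\,d\mu=\langle\LL_2\rangle+O\big(\eta m^2+m^{1/2}\D(Q_{\rho'})\big).\]
\end{lemma}

\begin{proof}
Nullity says that $\iint\LL_0\,dx\,dt=0$ and that $\LL_1=B_x\cdot h+B\cdot p$ for some compactly supported $B(x,t)$. So $\LL_1$ integrates to zero on each graph. At almost every bad time, Lemma \ref{first} gives $\int L\,d\mu_t=k\int\LL_0\,dx+O(m^{1/2}\|g\|_{\rho'}^2)$. It remains to estimate the Taylor remainder $\langle|h|^3+|p|^3\rangle$.

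Put $e(t)=\sum_i\int|p_i|^2dx$. By Lemma \ref{tilt}, $e\lesssim m$ at good times and $\int e\,dt\lesssim m^2$. By \eqref{slope},
\[\langle|p|^3\rangle\lesssim\int\big(\eta+m^{-1/2}\|g\|_{\rho'}^2\big)e\,dt\lesssim\eta m^2+m^{1/2}\D(Q_{\rho'}).\qedhere\]
\end{proof}

\begin{lemma}\label{null}
Let $f$ be smooth and compactly supported over $Q_8$. If $\nabla^\perp f=f\kk$ on each $\Gamma_t$, then $L_f$ is null.
\end{lemma}

\begin{proof}
On any smooth moving graph with normal velocity $W$, we have $\frac d{dt}\int f=\int f_t+(\nabla f-fH)\cdot W$. Therefore
\[\iint L_f=\iint(\nabla^\perp f-fH)\cdot(H-W)+f|H-\kk|^2 .\]
On the graph of $v+\epsilon\zeta$, each of $\nabla^\perp f-fH$, $H-W$ and $H-\kk$ is $O(\epsilon)$.
\end{proof}

Given $\varphi(x,t)$, put
\[\hat\varphi=\varphi+(\xi_1\varphi_x\xi^y+\varphi\kk^y)\cdot h .\]
On $\Gamma_t$ we have $\nabla\hat\varphi=\xi_1\varphi_x\xi+\varphi\kk$, since the two sides have the same $y$-components and the same product with $\xi$. Thus $L_{\hat\varphi}$ is null. From now on, good and bad refer to $(\rho,\rho')=(5,6)$.

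\begin{proposition}\label{energy}
We have $\D(Q_6)\lesssim m^2$. Consequently:
\begin{enumerate}
\item The bad times in $(-36,36)$ have measure $\lesssim m^2$. In particular, every cylinder in $Q_5$ of radius at least $Cm$ is full.
\item If $L$ is null and compactly supported over $Q_5$, then $\int L\,d\mu=\langle\LL_2\rangle+O(\eta m^2)$.
\item If $|v_x|\le\frac13$ and $v^*$ is optimal for $Q_8$, then $(Q_4,v^*)$ is flat, with height parameter $m(Q_8)$ and with $\eta^*\lesssim\eta$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\rho''<\rho<\rho'\le7$, and let $\varphi\in C_c^\infty(Q_\rho)$ be a cutoff equal to $1$ on $Q_{\rho''}$. Apply Lemma \ref{second} to $L_{\hat\varphi}$. Since $|\hat\varphi-\varphi|\lesssim m$ on $\M$ and $\langle|h|^2+|p|^2\rangle\lesssim m^2$, \eqref{D} gives
\[\D(Q_{\rho''})\lesssim m^2+m^{1/2}\D(Q_{\rho'}).\]
Starting from $\D(Q_7)\lesssim m^{1/2}$, three applications give $\D(Q_6)\lesssim m^2$. Now (1) follows from Chebyshev's inequality, and (2) from Lemma \ref{second}. For (3), Lemma \ref{holes} gives $|v^*-v|\le2m$ on $Q_7$, and we apply Lemma \ref{models}(1).
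\end{proof}

\section{A Local Inequality}\label{s:local}

For functions $\varphi,a,b$ of two variables $(\sigma,t)$, define
\begin{equation}\label{P}
\begin{aligned}
\zeta&=\tfrac12(\varphi_t+\varphi_{\sigma\sigma})-(a\varphi)_\sigma+(a^2-2b)\varphi,\\
\PP\varphi&=\tfrac12(\zeta_t+\zeta_{\sigma\sigma})+(b\varphi)_{\sigma\sigma}-(ab\varphi)_\sigma+b^2\varphi .
\end{aligned}
\end{equation}
The operator $\PP$ is linear in $\varphi$. If $u$ solves the heat equation and $\varphi\ge0$ has compact support, then $\iint u^2\,\PP\varphi=\iint\varphi|u_{\sigma\sigma}+au_\sigma+bu|^2\ge0$. We show that this inequality survives for Brakke flows.

\begin{proposition}\label{local}
Let $(Q_8,v)$ be flat, and let $d(X,t)=\operatorname{dist}(X,\Gamma_t)$. Let $\sigma(x,t)=(1+|v_x(0,0)|^2)^{1/2}x+O(\eta)$. Let $\varphi,a,b$ be smooth, with $\varphi\ge0$ supported in $\{|\sigma|\le1,|t|\le1\}$. Then
\[\int d^2\,(\PP\varphi)(\sigma(x,t),t)\,d\mu\ge-C\eta m^2\|\varphi\|_{C^{10}},\]
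where $C$ depends also on the $C^{10}$ norms of $a$ and $b$.
\end{proposition}

\begin{proof}
Move the tangent line of $v$ at the origin to the $x$-axis by a rigid motion. On $\M$, the new coordinate $x$ is $\sigma+O(\eta)$. By Proposition \ref{energy}(1), the model is flat on $Q_4$ in the new coordinates. So we may assume that $\sigma=x$ and that $v$ and its derivatives are $O(\kappa)$. The coefficients of each $\LL_2$ below are smooth functions of the derivatives of $v$. We may therefore compute them with $v=0$, at a cost of $O(\kappa m^2)$.

Let $\mathbf h=(0,h)$ and $\mathbf p=(\xi\cdot\tau)\tau-\xi$. Since $\D\ge|g|^2\mu$ and $|g+a\mathbf p+b\mathbf h|^2\ge0$,
\begin{equation}\label{square}
0\le\int\varphi\,d\D+\int2a\varphi\,\mathbf p\cdot g\,d\mu+\int2b\varphi\,\mathbf h\cdot g\,d\mu+\int\varphi|a\mathbf p+b\mathbf h|^2d\mu .
\end{equation}
The first term is $\int L_{\hat\varphi}\,d\mu+O(m^3)$. We have $\mathbf p\cdot H=-\xi\cdot H$, so \eqref{fv} removes $H$ from the next two terms. The four resulting integrands, and their quadratic parts at $v=0$, are
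\[\begin{array}{l|l}
L&\LL_2\\\hline
L_{\hat\varphi}&\frac12(\varphi_t+\varphi_{xx})|p|^2\\
\dv(2a\varphi\xi)-2a\varphi\,\mathbf p\cdot\kk&-(a\varphi)_x|p|^2\\
-\dv(2b\varphi\mathbf h)-2b\varphi\,\mathbf h\cdot\kk&-2(b\varphi)_x\,h\cdot p-2b\varphi|p|^2\\
\varphi|a\mathbf p+b\mathbf h|^2&\varphi|ap+bh|^2 .
\end{array}\]
The first is null by Lemma \ref{null}. The others are null because, on the graph of an $\epsilon$-perturbation of $v$, their integrals equal the corresponding terms of \eqref{square}, and $\mathbf p,\mathbf h,g$ are all $O(\epsilon)$ there.

Apply Proposition \ref{energy}(2), and integrate $h\cdot p=\frac12(|h|^2)_x$ by parts on each graph. We obtain
\[\big\langle\zeta|p|^2+\big((b\varphi)_{xx}-(ab\varphi)_x+b^2\varphi\big)|h|^2\big\rangle\ge-C\eta m^2 .\]

Finally take $f=\zeta|h|^2$. Then $L_f$ is null, and $\int L_f\,d\mu=\int f\,d\D=O(m^4)$. Its quadratic part at $v=0$ is $(\zeta_t-\zeta_{xx})|h|^2-4\zeta_xh\cdot p-2\zeta|p|^2$. Hence
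\[\langle\zeta|p|^2\rangle=\tfrac12\langle(\zeta_t+\zeta_{xx})|h|^2\rangle+O(\eta m^2),\]
and so $\langle|h|^2\PP\varphi\rangle\ge-C\eta m^2$. This differs from the stated integral by $O(\eta m^2)$. Indeed, $d^2=(1+O(\kappa))|h|^2$, we have $ds/dx=1+O(\kappa^2+|p|^2)$ on each graph, and the bad times have measure $\lesssim m^2$.
\end{proof}

\section{Centering}\label{s:centering}

Optimal models on overlapping cylinders may differ by as much as their heights. To add up the local inequalities, we need models which agree much better than that. In this section $(Q_8,v)$ is flat, and $\|\psi\|_*=\sup(|\psi|+|\psi_x|+|\psi_{xx}|)$.

\begin{proposition}\label{center}
There is a model $v'$ on $Q_3$ with $|v'-v|\lesssim m$ and
\begin{equation}\label{centered}
\Big|\int\psi\,(y-v')\,|\tau_1|\,d\mu\Big|\lesssim\eta m\|\psi\|_*\qquad\text{for all }\psi\in C_c^\infty(Q_3).
\end{equation}
We call such a model \emph{centered}. If $v''$ is a model which has these two properties on $Q_2$, then $|v'-v''|\lesssim\eta m$ on $Q_1$.
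\end{proposition}

\begin{proof}
Let $\bar h=\frac1k\sum h_i$ at good times and $\bar h=0$ at bad times. Let $\alpha_0=\xi_1(0,0)^2$. For $\varphi\in C_c^\infty(Q_5)$, \eqref{omega} and \eqref{boxh} give
\[\int\varphi h\,d\omega=\int\big[(\varphi_t-\tau_1^2\varphi_{xx})h-2\tau_1\varphi_x\partial_\tau h+\varphi(\tau_1^2-\xi_1^2)v_{xx}\big]d\mu .\]
Normalize $\|\varphi\|_*+\sup|\varphi_t|=1$. The left side is $O(\eta^2m)$, since $\omega(Q_5)\lesssim\kappa^2+m^2$. By Lemma \ref{tilt}, the last term contributes $O(\kappa m)$, and the bad times contribute $O(m^2)$. At good times $\tau_1^2=\alpha_0+O(\kappa+|p|)$. After integrating by parts on each graph, we get
\begin{equation}\label{heat}
\Big|\iint\bar h\,(\varphi_t+\alpha_0\varphi_{xx})\Big|\lesssim\eta m\,(\|\varphi\|_*+\sup|\varphi_t|).
\end{equation}

Fix a cutoff $\chi\in C_c^\infty(Q_5)$ equal to $1$ on $Q_{9/2}$. Given $\psi\in C_c^\infty(Q_4)$, let $\varphi$ solve $\varphi_t+\alpha_0\varphi_{xx}=-\psi$, by convolution with the backward heat kernel. Then $\|\varphi\|_*+\sup|\varphi_t|\lesssim\|\psi\|_*$ on $Q_5$. Applying \eqref{heat} to $\chi\varphi$ gives
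\[\iint\bar h\psi=\iint\bar h\big[(\chi_t+\alpha_0\chi_{xx})\varphi+2\alpha_0\chi_x\varphi_x\big]+O(\eta m\|\psi\|_*).\]
The integral on the right has the form $\iint u\psi$, where $u_t=\alpha_0u_{xx}$ on $Q_4$ and each derivative of $u$ is $\lesssim m$. Thus $v+u$ solves curve shortening flow up to an error of $C^1$ norm $\lesssim\eta m$. Lemma \ref{models}(3) gives a model $v'=v+u+O(\eta m)$ on $Q_3$. It satisfies \eqref{centered}, since the bad times contribute $O(m^3\|\psi\|_*)$.

For the last assertion let $w=v'-v''$. Subtracting the two instances of \eqref{centered} gives $|\iint\psi w|\lesssim\eta m\|\psi\|_*$. By Lemma \ref{models}(1), $|w_t-\alpha_0w_{xx}|\lesssim\eta m$ on $Q_{3/2}$. Multiply $w$ by a cutoff and use the heat kernel again. This expresses each value of $w$ in $Q_1$ as $\iint\psi w+O(\eta m)$ with $\|\psi\|_*\lesssim1$.
\end{proof}

\begin{proposition}[Improvement]\label{improve}
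Let $v'$ be centered and let $0<\delta\le\frac14$. On $\M$, with constants independent of $\delta$,
\[\sup_{Q_\delta}|y-v'|^2\lesssim\delta^{-3}\Big(\iint_{S_\delta}\osc^2+\eta^{1/3}m^2\Big)+e^{-c/\delta^2}m^2 .\]
\end{proposition}

\begin{proof}
Let $q=v+\bar h-v'$ at good times and $q=0$ at bad times. Then $|q|\lesssim m$, $\|q_x\|_{L^2(Q_2)}\lesssim m$, and $|\iint q\psi|\lesssim\eta m\|\psi\|_*$. Let $q_\epsilon$ be the mollification of $q$ in $x$ at scale $\epsilon$. The norm $\|\cdot\|_*$ involves no time derivatives, so duality gives $\|q_\epsilon\|_{L^1(Q_1)}\lesssim\eta m\epsilon^{-2}$. Also $\|q-q_\epsilon\|_{L^1(Q_1)}\lesssim\epsilon m$. Taking $\epsilon=\eta^{1/3}$, we get $\iint_{Q_1}|q|^2\lesssim\eta^{1/3}m^2$.

At almost every good time $|y-v'|\le\osc+|q|$ on the support, and the bad times have measure $\lesssim m^2$. Now apply Lemma \ref{height} to $v'$.
\end{proof}

\section{A Carleman Estimate}\label{s:carleman}

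In this section we fix a number $A\ge1$ and a time, which we call $0$.

\begin{definition}
We say that $\mathbf P(x,r)$ holds if $Q_r(x,0)$ is full and carries a model of height at most $r^{30}$ with $|v_x|\le\frac14-r$ and $|v_{xx}|\le A-r$. We say that $z$ has \emph{infinite order} if $m(Q_\rho(z,0))=O(\rho^N)$ as $\rho\to0$, for every $N$.
\end{definition}

\begin{proposition}\label{carleman}
There is $c_0=c_0(n,\Lambda)>0$ with the following property. Let $AR\le c_0$ and $r\le c_0R$. Suppose that $z$ has infinite order, that $\mathbf P(z,\rho)$ holds for all $\rho\le3R$, and that $\mathbf P(x,r)$ holds for $|x-z|\le R$. Then
\[\osc(x,t)\le\exp\Big(-\frac{R^2}{800r^2}\Big)r^{30}\qquad\text{whenever }\ 0<-t\le e^{-7}r^2,\quad|x-z|\le\frac R{20r}|t|^{1/2}.\]
\end{proposition}

\begin{proof}
Assume $z=0$. For $-r^2<t<0$ put
\[s=-t,\qquad\theta=\log\frac{r^2}s,\qquad\lambda=\Big(\frac R{20r}\Big)^2,\qquad\beta=\lambda(1+\theta),\qquad\ell=\Big(\frac s\beta\Big)^{1/2}.\]
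We work in the region $\Omega=\{\theta>2,\ |x|<10(s\beta)^{1/2}\}$, on which $|x|\le R/2$. Since $\lambda$ is large, $\ell$ is nearly constant on cylinders of radius $1000\ell$.

Choose points $(x_j,t_j)\in\Omega$, and write $\ell_j=\ell(t_j)$ and $NQ_j=Q_{N\ell_j}(x_j,t_j)$. We choose the points so that the cylinders $\frac14Q_j$ cover $\Omega$ and the cylinders $1000Q_j$ have bounded overlap. Let $m_j=m(64Q_j)$, and let $m_j^*$ be the largest $m_i$ with $(x_i,t_i)\in1000Q_j$.

\smallskip
\emph{Step 1: the cylinders are flat.} The cylinder $1000Q_j$ lies in $Q_{r/2}(x_j,0)$. It also lies in $Q_{\rho/2}(0,0)$ for $\rho=3Re^{-\theta_j/4}$. By hypothesis, it therefore carries a model with $|v_x|\le\frac14$, $|v_{xx}|\le A$, and height at most $\min(r,e^{-\theta_j/4})^{30}$. Since $\ell_j\ge r^2e^{-\theta_j}$, this height is at most $\min(r^{30},\ell_j^5)$.

By Proposition \ref{energy}(1), $64Q_j$ is full. By Proposition \ref{energy}(3), an optimal model for $64Q_j$ is flat on $32Q_j$, with height at most $m_j$ and $\eta\le\eta_j:=CA\ell_j$. Let $v_j$ be a centered model for this flat pair. It is defined on $12Q_j$, and $(8Q_j,v_j)$ is flat with height $\lesssim m_j$ and $\eta\lesssim\eta_j$.

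\smallskip
\emph{Step 2: the center.} Glue the $v_j$ into a function $w$ on $\Omega$, using a partition of unity subordinate to the $Q_j$. By Proposition \ref{center} and Lemma \ref{models}(1),
\begin{equation}\label{glue}
|\partial_x^i\partial_t^l(w-v_j)|\lesssim\ell_j^{-i-2l}\,\eta_jm_j^*\qquad\text{on }2Q_j .
\end{equation}
In particular $|w_x|\le\frac13$ and $|w_{xx}|+|w_t|\lesssim A$. Let $d(X,t)$ be the distance to the graph of $w(\cdot,t)$, and let
\[\sigma(x,t)=\int_0^x(1+|w_x|^2)^{1/2}\]
be arclength along it. Then $|\sigma_{xx}|\lesssim A$, and an integration by parts gives $|\sigma_t|\lesssim A+A^2R\lesssim A$. So on $8Q_j$, after rescaling and subtracting a constant, $\sigma$ satisfies the hypothesis of Proposition \ref{local}.

Suppose that $1000Q_j\subset\Omega$. By \eqref{glue}, $w$ is an approximate solution on $256Q_j$. Lemma \ref{models}(3) gives a model on $128Q_j$ within $C\eta_jm_j^*$ of $w$. Applying Lemma \ref{height} to that model, we get
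\begin{equation}\label{reverse}
m_j^2\lesssim\ell_j^{-3}\int_{128Q_j}d^2\,d\mu+\eta_j^2(m_j^*)^2 .
\end{equation}

\smallskip
\emph{Step 3: the weight.} Let $\psi(\theta)=\lambda(\theta+e^{-\theta/4})$ and $G=s^{-1/2}e^{-\sigma^2/4s}$. In \eqref{P} take
\[\varphi=se^{2\psi}G,\qquad a=-\frac\sigma{2s},\qquad b=\frac{\psi'}s .\]
We have $G_t+G_{\sigma\sigma}=0$, $G_\sigma=aG$ and $\theta_t=1/s$. It follows that $\zeta=-\psi'e^{2\psi}G$, and then that
\[\PP\varphi=-\frac{\psi''}{2s^2}\varphi .\]
Since $\psi''=\frac1{16}\lambda e^{-\theta/4}$ and $\ell^{-3}=\frac R{20}\lambda(1+\theta)^{3/2}e^{-\theta/2}s^{-2}$, this gives
\begin{equation}\label{gain}
\ell^{-3}\varphi\lesssim-R\,\PP\varphi .
\end{equation}
At scale $\ell$, the functions $\ell a$ and $\ell^2b$ are bounded together with their derivatives, and the derivatives of $\log\varphi$ are bounded. So on $1000Q_j$, $\varphi$ is comparable to its value $\varphi_j$ at the center.

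\smallskip
\emph{Step 4: summation.} Let $\chi$ be a cutoff in the variables $\theta$ and $\sigma(s\beta)^{-1/2}$. We take it equal to $1$ where $\theta\ge4$ and $|\sigma|\le7(s\beta)^{1/2}$, and supported where $\theta\ge3$ and $|\sigma|\le8(s\beta)^{1/2}$. Call $j$ \emph{marginal} unless $\chi=1$ on $1000Q_j$. Put
\[I=\int\chi\ell^{-3}\varphi\,d^2\,d\mu,\qquad S=\sum_j\varphi_jm_j^2,\qquad B=r^{60}\sum_{j\text{ marginal}}\frac R{\ell_j}\varphi_j .\]
Because $0$ has infinite order, $m_j$ decays faster than any power of $|t_j|$. So all sums and integrals below converge absolutely.

Split $\chi\varphi$ by a partition of unity in $(\sigma,t)$, subordinate to the cylinders of radius $\ell_j$ about the points $(\sigma(x_j,t_j),t_j)$. Apply Proposition \ref{local} to the $j$th piece and the model $v_j$. Then use \eqref{glue} to replace the distance to $v_j$ by $d$. By scaling, the total error for this piece is
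\[\lesssim\ell_j^{-1}\eta_j\varphi_j(m_j^*)^2\lesssim A\varphi_j(m_j^*)^2 .\]
Since $\PP$ is linear, we conclude that $\int d^2\,\PP(\chi\varphi)\,d\mu\ge-CAS$.

The difference $\PP(\chi\varphi)-\chi\PP\varphi$ is $O(\ell^{-4}\varphi)$, and its support is covered by marginal cylinders. So \eqref{gain} gives
\[I\lesssim ARS+B .\]
On the other hand, multiplying \eqref{reverse} by $\varphi_j$ and summing over nonmarginal $j$ gives
\[S\lesssim I+(AR)^2S+B .\]
If $c_0$ is small, we conclude that $S\lesssim B$.

\smallskip
\emph{Step 5: conclusion.} We have $\ell^{-1}\varphi=\beta^{1/2}e^{2\psi-\sigma^2/4s}$, and each unit range of $\theta$ contains $\lesssim\beta^2$ of the points $(x_j,t_j)$. A marginal index has $\theta_j\le5$ or $|\sigma|\ge6(s\beta)^{1/2}$ at its center. In the second case $2\psi-\sigma^2/4s\le-7\beta$. Therefore
\[B\lesssim R\lambda^3e^{2\psi(5)}r^{60}.\]

A point $(x,t)$ as in the statement has $\theta\ge7$ and $\sigma^2/4s\le\lambda$, and it lies in some $Q_j$. Since $\psi'\ge\frac34\lambda$ and $R/s^{1/2}=20\lambda^{1/2}e^{\theta/2}$,
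\[m_j^2\le\frac S{\varphi_j}\lesssim\lambda^4e^{\theta/2}e^{\lambda-\frac32\lambda(\theta-5)}r^{60}\lesssim\lambda^4e^{-2\lambda}r^{60}.\]
Hence $\osc(x,t)\le2m_j\le e^{-\lambda/2}r^{30}$ when $\lambda$ is large.
\end{proof}

\section{The Global Argument}\label{s:global}

In this section we prove Theorem \ref{technical}. We first find many points of infinite order.

\begin{lemma}\label{infinite}
For almost every $(z,t_0)\in Z$, we have $m(Q_\rho(z,t_0))=O(\rho^N)$ for every $N$. Moreover, there is an integer $A$ such that for all $\rho\le1/A$, the cylinder $Q_\rho(z,t_0)$ is full and carries a model of height at most $\rho^{31}$ with $|v_x|\le\frac15$ and $|v_{xx}|\le A/2$.
\end{lemma}

\begin{proof}
We may assume that $t_0$ is typical, good, and a density point of the good times. We may also assume that $(z,t_0)$ is a density point of $Z$ with respect to parabolic cylinders, and that the $k$ graphs at time $t_0$ have a common tangent line at $z$. In this proof, all cylinders are centered at $(z,t_0)$.

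Small cylinders are full. By Lemma \ref{typical}(3), the tangent line is a model of height $o(\rho)$ on $Q_\rho$, and its slope is at most $\frac18$. By Proposition \ref{energy}(3), an optimal model for $Q_{16\rho}$ is flat on $Q_{8\rho}$, with $\eta\to0$ as $\rho\to0$. Also $\osc\le2m(Q_{16\rho})$ there, and $\osc=0$ on $Z$. So for fixed $\delta$, Proposition \ref{improve} gives
\[m(Q_{\delta\rho})\le\big(Ce^{-c/\delta^2}+o(1)\big)m(Q_{16\rho})\qquad\text{as }\rho\to0 .\]
Given $N$, choose $\delta$ with $Ce^{-c/\delta^2}<(\delta/16)^N$ and iterate. This proves the first assertion.

By Lemmas \ref{holes} and \ref{models}(1), optimal models for $Q_{4\rho}$ and $Q_{8\rho}$ differ by $O(\rho^N)$ in $C^2(Q_\rho)$. Summing over dyadic scales proves the second assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{technical}]
Fix a good typical time, and translate it to $0$. For an integer $A$, let $Z_A$ be the set of points $z$ at which Lemma \ref{infinite} holds with this $A$. It is enough to prove the conclusion at almost every $z_0\in Z_A$. We will choose a small $\delta$ and then a large $K$, depending only on $n$ and $\Lambda$.

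By the Lebesgue density theorem and Egorov's theorem, for almost every $z_0\in Z_A$ there are $x_-<z_0<x_+$, with $L=x_+-x_-$ as small as we like, such that
\begin{equation}\label{dense}
\overline{Z_A}\text{ has density greater than }1-\delta/1280\text{ in }(x_\pm-\rho,x_\pm+\rho)\text{ for all }\rho\le3L .
\end{equation}
Indeed, it suffices that $z_0$ be a density point of a set on which the density of $\overline{Z_A}$ tends to $1$ uniformly. Put $r_0=L/K$ and $I(r)=[x_--Kr,\,x_++Kr]$.

\smallskip
\textbf{Claim.} If $L$ is small enough, then $\mathbf P(x,r)$ holds for all $r\le r_0$ and all $x\in I(r)$.

\smallskip
\emph{Proof of Claim.} First let $\delta r_0/8\le r\le r_0$. Then $Q_r(x,0)\subset Q_{4L}(z_0,0)$, and we use the model which Lemma \ref{infinite} provides on $Q_{8L}(z_0,0)$. Its height is at most $(8L)^{31}$, which is less than $r^{30}$ for small $L$. Fullness follows from Proposition \ref{energy}(1).

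Now assume the claim for some $r$, and let $x\in I(\delta r/8)$. Let $2R$ be the distance from $x$ to the ends of $I(r)$. Then $Kr/4\le R\le\frac34L$, and $x$ is within $2R$ of $x_-$ or $x_+$. By \eqref{dense} with $\rho=4R$, there is $z\in Z_A$ with $|x-z|<\delta R/320$.

For large $K$ and small $L$, Proposition \ref{carleman} applies at $z$. Taking $\delta\le\frac1{10}$, it gives
\begin{equation}\label{small}
\osc(x',t)\le e^{-R^2/800r^2}r^{30}\qquad\text{for }\ |x'-x|\le\frac{\delta R}{320},\quad2\Big(\frac{\delta r}8\Big)^2<-t<3\Big(\frac{\delta r}8\Big)^2 .
\end{equation}
For large $K$, this region contains the rescaled strip $S_\delta$ of the cylinder $Q_r(x,0)$. Let $v$ be the model given by $\mathbf P(x,r)$. It is flat with $\eta\lesssim Ar$. By Proposition \ref{improve}, the squared height of a centered model $v'$ on $Q_{\delta r/8}(x,0)$ is at most
\[C\Big(\delta^{-3}e^{-cK^2}+\delta^{-3}(Ar)^{1/3}+e^{-c/\delta^2}\Big)r^{60}.\]
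This is less than $(\delta r/8)^{60}$ if we choose $\delta$, then $K$, then $L$. The first two $x$-derivatives of $v'-v$ are $O(r^{28})$ there, which is less than $r-\delta r/8$. The smaller cylinder is full by Proposition \ref{energy}(1). So $\mathbf P(x,\delta r/8)$ holds, and the claim follows by induction.

\smallskip
Letting $r\to0$, we find that $\osc(x,0)=0$ on $[x_-,x_+]$. So the $k$ graphs at time $0$ coincide over this interval with the graph of a single function $u$.

It remains to show that $u$ is smooth. Near a point of $(x_-,x_+)$, the number $R$ above stays bounded below as $r\to0$. So \eqref{small} gives $\osc(x,t)\le e^{-c/|t|}$ for small $t<0$, locally uniformly in $x$. Use this in Proposition \ref{improve}, with optimal models and an arbitrary $\delta'$. As $\rho\to0$ we get
\[m(Q_{\delta'\rho}(x,0))\le\big(Ce^{-c/\delta'^2}+o(1)\big)m(Q_{16\rho}(x,0))+C_{\delta'}e^{-c/\rho^2}.\]
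Hence $m(Q_\rho(x,0))=O(\rho^N)$ for every $N$, locally uniformly in $x$. By Lemma \ref{models}(1), each derivative of the optimal models at $(x,0)$ converges faster than any power of $\rho$. So $u$ has locally uniform Taylor expansions of every order, and it is smooth.
\end{proof}

\section{Proof of Main Theorems}\label{s:proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $t_0$ be a typical time at which $\mu_{t_0}$ is integral and $H\in L^2_{loc}(\mu_{t_0})$. At $\mu_{t_0}$-almost every $X_0$ there is an approximate tangent line, with some multiplicity $k$. Choose coordinates whose origin is very near $(X_0,t_0)$ and whose $x$-axis is very near this line, and rescale parabolically so that a small length $r$ becomes $1$. We make these choices from a fixed countable dense family.

By Lemma \ref{typical}(3), the part of $\M$ in $\{|x|<9,\ |y|<1,\ |t|<64\}$ is as close to the $x$-axis as we like. It is therefore a Brakke flow in $\{|x|<9\}$ by itself. By Lemma \ref{typical}(1), the rescaled integral of $|H|^2$ is $O(r)$. So Theorem \ref{structure} applies at most times, and by Lemma \ref{typical}(2) it gives $k$ graphs. Thus $(Q_8,0)$ is flat.

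For small $r$, the rescaled integral of $|H|^2$ at time $t_0$ is less than $\epsilon_0^2$, and $\mu_{t_0}$ is also a sum of $k$ graphs of very small slope. They all pass through $X_0$, because the density there is $k$. So $(X_0,t_0)$ lies over $Z$.

Apply Theorem \ref{technical} to the countably many flows which arise in this way. We find that for almost every $t$, the set $\Sigma_t$ of points of $\spt\mu_t$ near which $\mu_t$ is not an integer multiple of a smooth curve has $\mu_t$-measure zero. This set is relatively closed. By Lemma \ref{typical}(3), $\mu_t$ has positive lower density at every point of its support. Hence $\mathcal H^1(\Sigma_t)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{example}]
It suffices to treat $d=1$ and $n=2$. The general case follows by taking the product with $\R^{d-1}$ and including it in $\R^n$.

Let $f=0$ on $E$. On each component $(t_1,t_2)$ of $(0,1)\setminus E$, let $f(t)=e^{-1/(t-t_1)}e^{-1/(t_2-t)}$. Cauchy's estimates give $|\partial_t^qe^{-1/t}|\le C^q(q!)^2e^{-1/2t}$. So $f$ is smooth, it vanishes to infinite order on $E$, and $|f^{(q)}|\le C^{q+1}(2q)!$.

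We look for a solution $u=\sum_ju_j(t)x^j/j!$ of
\[u_{xx}=(1+u_x^2)u_t,\qquad u(0,t)=f(t),\qquad u_x(0,t)=0 .\]
The equation determines each $u_j$ as a polynomial without constant term in $f$ and its derivatives. By the Cauchy--Kovalevskaya theorem, there is an analytic solution near the origin of
\[W_{xx}=(1+W_x^2)W_{zz},\qquad W(0,z)=\sum_qC^{q+1}z^{2q},\qquad W_x(0,z)=0,\]
and its Taylor coefficients are nonnegative. Since $\binom qp\le\binom{2q}{2p}$, the Leibniz rule and induction on $j$ give
\[\sup|\partial_t^qu_j|\le\partial_x^j\partial_z^{2q}W(0,0).\]
So the series and all its derivatives converge for $|x|<\epsilon$, uniformly in $t$. Thus $u$ is a smooth solution of curve shortening flow, analytic in $x$.

Let $\mu_t$ be the sum of the length measures of the $x$-axis and the graph of $u(\cdot,t)$, in the strip $\{|x|<\epsilon\}$. This is an integral Brakke flow. If $t\in E$, then every $u_j(t)$ vanishes, so $\mu_t$ is the axis with multiplicity two. If $t\notin E$, then $u(0,t)>0$, so the analytic function $u(\cdot,t)$ vanishes on no interval. Such times accumulate at every point of $E$. So every space-time neighborhood of a point of $\spt\mu_t$ with $t\in E$ contains two distinct sheets which converge to the axis. The support is therefore not a smooth family of embedded curves in any such neighborhood.
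\end{proof}

\end{document}
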